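\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\textit{\underline{Step #1:} #2}\par\noindent}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\title{Convergence of Degenerate Cahn--Hilliard Systems\\
to Surface Diffusion with Triple Junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the sharp interface limit that Garcke and Novick-Cohen derived formally for the
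multicomponent Cahn--Hilliard system with degenerate mobility. For well-prepared data, all weak
solutions converge to surface diffusion with triple junctions for as long as this flow is smooth.
The result holds for the standard symmetric model in every dimension and for any number of phases.
In the plane it covers all Young angles between three phases, and hence the curve diffusion flow with
any contact angle $\alpha\in(0,\pi)$. We first show convergence for all times to a generalized
solution, without assuming convergence of the energies, and then prove weak--strong uniqueness.
The main estimate bounds the failure of equipartition linearly by the excess energy.
\end{abstract}

\noindent{\bf AMS-Classification:} 35B25, 35K35, 35K65, 53E40

\section{Introduction and Main Result}

Surface diffusion moves an interface by transporting mass along it. The law goes back to Mullins
\cite{Mu}, and for plane curves it is called the curve diffusion flow. Abels and Butz \cite{AB}
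studied a curve that meets a line at a fixed angle, with no flux through its end points. They showed
that the $L^2$-norm of the curvature diverges if the maximal time of existence is finite.
Angle and flux conditions of this kind are expected to arise from a diffuse interface model. By formal
asymptotics, Cahn, Elliott, and Novick-Cohen \cite{CEN} obtained surface diffusion from the degenerate
Cahn--Hilliard equation. From the corresponding system, Garcke and Novick-Cohen \cite{GN} obtained the
motion of a network together with the conditions at its triple junctions. The purpose of this article
is to prove the limit for systems.

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded smooth domain with outer normal $n_\Omega$. Let $N\ge3$
and $\gamma_1,\dots,\gamma_N>0$. For $u$ with values in
$\mathcal S=\{u\in[0,1]^N:\sum_iu_i=1\}$ we consider the energy
\begin{equation}\label{energy}
E_\eps(u)=\sum_i\gamma_i\int_\Omega\Big(\frac\eps2|\nabla u_i|^2+\frac{u_i(1-u_i)}{2\eps}\Big)
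+\frac\theta\eps\sum_i\int_\Omega u_i\ln u_i
\end{equation}
and the system
\begin{equation}\label{CH}
\eps^2\partial_tu_i=\Div\sum_ju_iu_j\nabla\Big(\mu_i-\mu_j+\theta\ln\frac{u_i}{u_j}\Big),
\qquad \mu_i=\gamma_i\big(-\eps^2\Delta u_i+\tfrac12-u_i\big),
\end{equation}
with Neumann and no-flux conditions on $\partial\Omega$. Equal weights $\gamma_i$ give the standard
model. Unequal weights produce unequal surface tensions, as in \cite{BL}. The temperature
$\theta=\theta(\eps)\ge0$ is always assumed to satisfy
\begin{equation}\label{temp}
\theta\ln(1/\eps)\to0\qquad\text{as }\eps\to0 .
\end{equation}
This includes the deep quench problem $\theta=0$ and all positive powers of $\eps$.

To describe the limit, put $m=\pi/8$ and $\sigma_{ij}=m(\gamma_i+\gamma_j)$. Let $\Gamma_{ij}$ be the
interface between phases $i$ and $j$, and let $\nu_{ij}$ be its unit normal pointing into phase $i$.
Let $V_{ij}$ be the velocity in this direction and $H_{ij}=-\Div_\Gamma\nu_{ij}$. The motion law is
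\begin{equation}\label{SD}
V_{ij}=-\Div_\Gamma X_{ij},\qquad X_{ij}=m\sigma_{ij}\nabla_\Gamma H_{ij}\qquad\text{on }\Gamma_{ij}.
\end{equation}
At a junction of phases $i,j,l$, let $\beta$ run through the pairs $ij,jl,li$, and let $\tau_\beta$ be
the inner conormal of $\Gamma_\beta$. There we require Young's law, continuity of the chemical
potentials, and balance of fluxes:
\begin{equation}\label{junction}
\sum_\beta\sigma_\beta\nu_\beta=0,\qquad \sum_\beta\sigma_\beta H_\beta=0,\qquad
X_\beta\cdot\tau_\beta\ \text{ is independent of }\beta .
\end{equation}
At the outer boundary we require
\begin{equation}\label{wall}
\nu_{ij}\cdot n_\Omega=0,\qquad X_{ij}\cdot n_\Omega=0\qquad\text{on }\Gamma_{ij}\cap\partial\Omega .
\end{equation}

\begin{definition}[Smooth Solution]
A family of partitions of $\Omega$ into $N$ possibly empty phases, with indicator functions
$\bar\chi(t)=(\bar\chi_1,\dots,\bar\chi_N)(t)$, $t\in[0,T_0]$, is a \textbf{smooth solution} if:
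\begin{enumerate}
\item The interfaces $\Gamma_{ij}(t)$ are compact embedded hypersurfaces, smooth up to their
boundaries jointly in space and time.
\item Near each point of $\overline\Omega$ there is one phase, or there are two phases separated by one
interface, or there are three phases separated by three interfaces with a common boundary $\Sigma$.
The last case occurs only in the interior of $\Omega$.
\item The equations \eqref{SD}--\eqref{wall} hold.
\end{enumerate}
\end{definition}

For local existence of classical solutions see \cite{GN} and \cite{GG}. The energy of a partition
$\chi$ is $P(\chi)=m\sum_i\gamma_i|\nabla\chi_i|(\Omega)$. We use the following hypothesis.
\begin{itemize}
\item[(H)] Either all $\gamma_i$ are equal, or $d=2$ and, for any four distinct indices,
\[
\frac1{\gamma_k}<\frac1{\gamma_i}+\frac1{\gamma_j}+\frac1{\gamma_l}
+2\Big(\frac1{\gamma_i\gamma_j}+\frac1{\gamma_j\gamma_l}+\frac1{\gamma_l\gamma_i}\Big)^{1/2}.
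\]
\end{itemize}
The inequality serves to exclude the nucleation of a fourth phase at a junction. For three phases in
the plane (H) is no restriction, and all surface tensions obeying the strict triangle inequality occur.
Weak solutions of \eqref{CH} are those of Elliott and Garcke \cite{EG} with the energy inequality, see
Definition~\ref{weak}. They exist for all data in $H^1(\Omega;\mathcal S)$.

\begin{theorem}[Sharp Interface Limit]\label{main}
Assume (H), and let $\bar\chi$ be a smooth solution on $[0,T_0]$. Let $u^\eps$ be any weak solutions of
\eqref{CH} such that
\begin{equation}\label{prepared}
u^\eps(0)\to\bar\chi(0)\ \text{ in }L^1(\Omega),\qquad E_\eps(u^\eps(0))\to P(\bar\chi(0)).
\end{equation}
Then $u^\eps\to\bar\chi$ in $C([0,T_0];L^1(\Omega))$, and $E_\eps(u^\eps(t))\to P(\bar\chi(t))$ for
every $t\in[0,T_0]$. Initial data satisfying \eqref{prepared} exist.
\end{theorem}

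The flow studied in \cite{AB} is obtained by reflection.

\begin{cor}[Contact Angles]\label{angle}
Let $\alpha\in(0,\pi)$. Let $\Gamma_t$, $t\in[0,T_0]$, be a smooth family of embedded arcs moving by
$V=-\partial_{ss}\kappa$, with end points on $\R\times\{0\}$ at which $\partial_s\kappa=0$. Suppose that
the arcs otherwise lie above this line and enclose with it a region with interior angles $\alpha$. Then
$\Gamma_t$ is the interface $\Gamma_{13}(t)$ of a limit as in Theorem~\ref{main}, for $N=3$ and suitable
$\Omega$ and $\gamma_i$.
\end{cor}

For the scalar equation with constant mobility, the limit is the Mullins--Sekerka flow. This was proved
for smooth flows by Alikakos, Bates, and Chen \cite{ABC} and in a varifold setting by Chen \cite{Ch}.
For degenerate mobilities even the formal analysis is delicate: with a quartic potential, bulk diffusion
can survive in the limit \cite{LMS}. The lack of a rigorous derivation is pointed out in \cite{GKNZ}
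and in \cite{CNP}, where steady states are compared. We know of no earlier convergence result for a
degenerate system with triple junctions.

Our uniqueness argument uses the relative energies and gradient flow calibrations that Fischer, Hensel,
Laux, and Simon \cite{FHLS} introduced for multiphase mean curvature flow; see \cite{HL} for double
bubbles. Their diffuse counterpart is due to Fischer, Laux, and Simon \cite{FLS}. It was carried over to
Allen--Cahn equations with contact angles in \cite{HM} and to a class of Allen--Cahn systems in
\cite{FM}. Kroemer and Laux \cite{KL} used calibrations to prove a stability principle for two-phase
surface diffusion.

We divide the proof by means of a generalized notion of solution. For a partition $\chi$ of finite
perimeter, let $I_{ij}$ be the common reduced boundary of phases $i$ and $j$ in $\Omega$, with normal
$\nu_{ij}$ pointing into phase $i$. By \cite[Section 4.4]{AFP},
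\[
\nabla\chi_i=\sum_{j\ne i}\nu_{ij}\,\mathcal H^{d-1}|_{I_{ij}},\qquad
P(\chi)=\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}(I_{ij}).
\]
We write $\omega_{ij}=\mathcal H^{d-1}|_{I_{ij}(t)}\,dt$ on $\Omega\times(0,T)$. A \emph{test pair}
$(k,A)$ consists of a function $k$ with values in $\R^N$ and a skew-symmetric matrix field $A$, both of
class $C^2(\overline\Omega\times[0,T])$, with $An_\Omega=0$ on $\partial\Omega$. We put
\[
k_{ij}=k_i-k_j,\qquad B=\Div A,\qquad D_t=\partial_t+B\cdot\nabla,\qquad
\Lambda=\|A\|_\infty+\|\nabla k\|_\infty,
\]
where the divergence is taken row by row. The Jacobian matrix of $B$ is denoted by $\nabla B$.

\begin{definition}[Dissipative Solution]
Let $\chi\in C([0,\infty);L^1(\Omega))$ be a family of partitions, and let $E$ be a nonincreasing
function with $P(\chi(t))\le E(t)$. We call $(\chi,E)$ a \textbf{dissipative solution} if there is a
constant $C_*$ such that, for all $T>0$ and all test pairs,
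\begin{multline}\label{diss}
\Big[E-\int_\Omega k\cdot\chi\Big]_0^T+\int_0^T\!\!\int_\Omega\chi\cdot D_tk
+\sum_{i<j}\sigma_{ij}\int\nu_{ij}\cdot\nabla B\,\nu_{ij}\,d\omega_{ij}\\
\le\frac1{4m}\bigg(\Big(\sum_{i<j}\int|A\nu_{ij}-m\nabla_\Gamma k_{ij}|^2d\omega_{ij}\Big)^{1/2}
+C_*\Lambda\sqrt{\delta_T}\bigg)^2+C_*\|\nabla B\|_\infty\delta_T .
\end{multline}
Here $\nabla_\Gamma$ is the gradient along $I_{ij}$, and $\delta_T=\int_0^T(E-P(\chi))\,dt$ is the
excess energy.
\end{definition}

The use of an excess energy to absorb defects follows the idea of energy-variational solutions, see
\cite{EL}. If $\delta_T=0$, then \eqref{diss} yields a distributional solution with the sharp energy
inequality, see Remark~\ref{BV}. The two halves of the proof are the following results. The first one is
not restricted by topological changes and does not need (H).

\begin{theorem}[Convergence for All Times]\label{global}
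Let $u^\eps$, $\eps\to0$, be a sequence of weak solutions with bounded initial energies. Along a
subsequence, $u^\eps\to\chi$ in $C([0,T];L^1(\Omega))$ for all $T$, where $(\chi,E)$ is a dissipative
solution with $C_*=C_*(d,N,\gamma)$. Moreover, $E(0)=\lim E_\eps(u^\eps(0))$, and for all $t$
\[
P(\chi(t))\le\liminf E_\eps(u^\eps(t))\le\limsup E_\eps(u^\eps(t))\le E(t).
\]
\end{theorem}

\begin{theorem}[Weak--Strong Uniqueness]\label{unique}
Assume (H). Let $\bar\chi$ be a smooth solution on $[0,T_0]$, and let $(\chi,E)$ be a dissipative
solution with $\chi(0)=\bar\chi(0)$ and $E(0)=P(\bar\chi(0))$. Then $\chi=\bar\chi$ and $E=P(\bar\chi)$
on $[0,T_0]$.
\end{theorem}

There are two main difficulties. First, the field $B$ is divergence free, so it stretches the diffuse
profile wherever it changes the area of the interface. The resulting error is the difference between
the gradient and potential parts of the energy. This difference disappears if the energies converge
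\cite{LM}. In general the energy bounds it only by $\sqrt{\delta_T}$, which is too weak for Gronwall's
lemma. In Proposition~\ref{equi} we use the degenerate dissipation to obtain a bound linear in $\delta_T$.

Second, a fourth order flow needs three derivatives of the calibration. This is incompatible with the
condition in \cite{FHLS} that the length of the calibration decreases quadratically in the distance to an
interface ending at a junction. We let it decrease to high order in the direction that prolongs the
interface.

The method gives no rate of convergence, and it uses the additive form of \eqref{energy}.
Section~\ref{pre} treats weak solutions of \eqref{CH}. Theorem~\ref{global} is proved in
Section~\ref{limit}. We construct calibrations in Section~\ref{calib} and prove the remaining results in
Section~\ref{final}.

\section{Preliminaries}\label{pre}

For $s\in[0,1]$ let
\[
a(s)=\sqrt{s(1-s)},\qquad \varphi(s)=\arcsin(2s-1),\qquad \psi(s)=\frac1m\int_0^sa .
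\]
Then $\varphi'=1/a$, $a=\frac12\cos\varphi$, $aa'=\frac12-s$, and $\psi(s)+\psi(1-s)=1$. We abbreviate
\[
a_i=a(u_i),\qquad b_{ij}=\sqrt{u_iu_j}\quad(i\ne j),\qquad p_i=\eps\nabla u_i,\qquad
\mu_{ij}=\mu_i-\mu_j .
\]
Note that $b_{ij}\le a_i$. Sums over $j$ of quantities indexed by $ij$ omit $j=i$. A vector field is
\emph{tangential} if its normal component vanishes on $\partial\Omega$.

For a skew-symmetric field $A$, a function $f$, and a smooth hypersurface with unit normal $\nu$, the
field $B=\Div A$ satisfies
\begin{equation}\label{skew}
\Div B=0,\qquad \Div(A\nabla f)=-B\cdot\nabla f,\qquad B\cdot\nu=-\Div_\Gamma(A\nu).
\end{equation}
The last identity follows from the second with $f$ the signed distance. Applied to $\partial\Omega$, it
shows that $B$ is tangential for every test pair.

\subsection{Weak Solutions}

\begin{definition}[Weak Solution]\label{weak}
A \textbf{weak solution} of \eqref{CH} is a function
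$u\in C([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^2)$ with values in $\mathcal S$ and tangential
gradients, together with fields $q_{ij}=-q_{ji}\in L^2(\Omega\times(0,\infty))$ vanishing where
$b_{ij}=0$, such that in the sense of distributions
\begin{gather}
\eps\frac d{dt}\int_\Omega u_if=-\sum_j\int_\Omega b_{ij}q_{ij}\cdot\nabla f
\qquad\text{for all }f\in H^1(\Omega),\label{cont}\\
\eps b_{ij}q_{ij}=\nabla(b_{ij}^2\mu_{ij})-\mu_{ij}\nabla b_{ij}^2
+\theta(u_j\nabla u_i-u_i\nabla u_j),\label{const}
\end{gather}
and such that, with $|q|^2=\sum_{i<j}|q_{ij}|^2$, for all $t\ge0$
\begin{equation}\label{ei}
E_\eps(u(t))\le\widetilde E_\eps(t):=E_\eps(u(0))-\frac1\eps\int_0^t\!\!\int_\Omega|q|^2<\infty .
\end{equation}
\end{definition}

\begin{prop}
For every $u(0)\in H^1(\Omega;\mathcal S)$ there is a weak solution.
\end{prop}

\begin{proof}
We recall the construction of \cite{EG} in order to verify \eqref{ei}. For $\delta>0$ let
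$M(s)=\min\{s_+,1\}+\delta$, and define $F\ge0$ by $F''=1/M$ and $F(1)=F'(1)=0$. Let $u$ range over the
hyperplane $\sum u_i=1$. Replace the mobility $u_iu_j$ by $M_{ij}=M(u_i)M(u_j)/\sum_lM(u_l)$, whose
denominator is at least $1$. Replace $s\ln s$ by $F(s)+s-1$, and replace $s(1-s)$ by a function in
$C_c^\infty(\R)$ that agrees with it on $[0,1]$.

The new system is uniformly parabolic, and its potential has bounded second derivatives. The Galerkin
method gives a solution $u^\delta\in L^2_{loc}([0,\infty);H^3)$ satisfying the corresponding versions of
\eqref{cont}--\eqref{ei}. Testing with $F'(u_i^\delta)$ and using $\sum_i\nabla u_i^\delta=0$ gives
\[
\frac d{dt}\sum_i\int_\Omega F(u_i^\delta)+\sum_i\gamma_i\int_\Omega|\Delta u_i^\delta|^2
\le C_\eps\int_\Omega|\nabla u^\delta|^2 .
\]
On bounded time intervals, $u^\delta$ is therefore bounded in $L^\infty H^1\cap L^2H^2\cap H^1(H^1)'$,
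and $q^\delta$ is bounded in $L^2$. A subsequence converges weakly in these spaces, and $u^\delta\to u$
strongly in $CL^2\cap L^2H^1$. Since $F(s)\ge s_-^2/(2\delta)$, the limit takes values in $\mathcal S$.

Truncation is continuous on $H^1$, so $M_{ij}\to u_iu_j$ in $L^2H^1$ and boundedly almost everywhere.
Thus \eqref{cont} and \eqref{const} pass to the limit. Lower semicontinuity gives \eqref{ei}, because $F$
increases to $s\ln s-s+1$ on $[0,1]$. Finally we set $q_{ij}=0$ where $b_{ij}=0$, which preserves all
three relations.
\end{proof}

\subsection{Admissible Test Fluxes}

The following statements hold for a weak solution at almost every time. The first is the inequality of
Lions and Villani \cite{LV}.

\begin{lemma}\label{root}
We have $\int_\Omega|\nabla\sqrt{u_i}|^4\le C\int_\Omega|\nabla^2u_i|^2$. Hence every Lipschitz function
of $(\sqrt{u_1},\dots,\sqrt{u_N})$ lies in $W^{1,4}(\Omega)$. This applies to $a_i$, $b_{ij}$, and
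$\varphi(u_i)$.
\end{lemma}

\begin{proof}
Since $u_i\in H^2\cap L^\infty$, we have $\nabla u_i\in L^4$. By the Neumann condition,
\[
\int_\Omega\frac{|\nabla u_i|^4}{(u_i+\delta)^2}
=\int_\Omega\frac{\Div(|\nabla u_i|^2\nabla u_i)}{u_i+\delta}
\le C\int_\Omega\frac{|\nabla u_i|^2}{u_i+\delta}\,|\nabla^2u_i| .
\]
Apply the Cauchy--Schwarz inequality and let $\delta\to0$.
\end{proof}

Define the truncation $\bar\mu_{ij}=\max\{-1,\min\{1,\mu_{ij}\}\}$ and the fields
\[
Z_{ij}=2\eps\big(\sqrt{u_j}\,\nabla\sqrt{u_i}-\sqrt{u_i}\,\nabla\sqrt{u_j}\big),\qquad
G_{ij}=\eps^2q_{ij}-\theta Z_{ij}.
\]
Formally, $G_{ij}=\eps b_{ij}\nabla\mu_{ij}$.

\begin{lemma}\label{flux}
\begin{enumerate}
\item We have $b_{ij}^2\bar\mu_{ij}\in H^1(\Omega)$, and
\begin{equation}\label{trunc}
\big|\eps\nabla(b_{ij}^2\bar\mu_{ij})-\bar\mu_{ij}\,\eps\nabla b_{ij}^2\big|\le b_{ij}|G_{ij}| .
\end{equation}
\item Let $U_{ij}=-U_{ji}\in L^4(\Omega)$ be such that $b_{ij}U_{ij}$ is in $H^1(\Omega)$ and tangential.
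Put $Y_i=\sum_jb_{ij}U_{ij}$. Then, with the quotient set to zero where $u_i=0$,
\begin{equation}\label{test}
\sum_i\int_\Omega\Big(-\mu_i\,\eps\Div Y_i+\theta\,\frac{p_i\cdot Y_i}{u_i}\Big)
=\eps^2\sum_{i<j}\int_\Omega q_{ij}\cdot U_{ij}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the indices. By \eqref{const}, $\eps\nabla(b^2\mu)=bG+\eps\mu\nabla b^2$. We use the product rule
for $b^2\mu/(b+\delta)$ and let $\delta\to0$. Since $G$ and $\nabla b$ vanish almost everywhere on
$\{b=0\}$, this gives
\[
b\mu\in W^{1,4/3}\cap L^2,\qquad \eps\nabla(b\mu)=G+\eps\mu\nabla b .
\]
Now $b\bar\mu=\max\{-b,\min\{b,b\mu\}\}$, so
$\eps\nabla(b\bar\mu)=1_{\{|\mu|<1\}}G+\eps\bar\mu\nabla b$. This proves the first part.

For the second part, test the displayed identity with the tangential field
$bU/(b+\delta)\in H^1\cap L^4$:
\[
\int_\Omega\frac b{b+\delta}\,G\cdot U
=-\eps\int_\Omega\mu\Big(\frac b{b+\delta}\Div(bU)+\frac{\delta b}{(b+\delta)^2}\nabla b\cdot U\Big).
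\]
As $\Div(bU)=0$ almost everywhere on $\{b=0\}$, dominated convergence gives
$\int G\cdot U=-\eps\int\mu\Div(bU)$. Summing over the pairs yields \eqref{test}.
\end{proof}

We also use the stress tensors $\mathsf T_i\in W^{1,4/3}(\Omega)$, which satisfy
\begin{equation}\label{stress}
\mathsf T_i=\gamma_i\big(\tfrac12(|p_i|^2+a_i^2)\,\mathrm{Id}-p_i\otimes p_i\big),\qquad
\mu_ip_i=\eps\Div\mathsf T_i .
\end{equation}

\section{Convergence to a Dissipative Solution}\label{limit}

In this section we prove Theorem~\ref{global}. We omit the index $\eps$ on $u$ and $q$.

\subsection{Compactness and Approximate Normals}

Let $E^0_\eps$ be the energy \eqref{energy} with $\theta=0$. For $\eps\le1/e$ we have
$0\le-s\ln s\le2\ln(1/\eps)\,s(1-s)+\eps$ on $[0,1]$. So \eqref{temp} gives
$|E_\eps-E^0_\eps|\le o(1)(1+E_\eps^0)$. By \eqref{ei}, both $\sup_tE_\eps^0(u(t))$ and
$\eps^{-1}\iint|q|^2$ are bounded.

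Since $a_ip_i/\eps=m\nabla\psi(u_i)$, the functions $\psi(u_i(t))$ are bounded in $BV$. Hence all $u(t)$
lie in a compact subset of $L^1$. By \eqref{cont},
\[
\Big|\int_\Omega(u_i(t)-u_i(t'))f\Big|\le C\|\nabla f\|_\infty|t-t'|^{1/2}.
\]
The theorems of Arzel\`a--Ascoli and Helly give a subsequence with $u\to\chi$ in $C([0,T];L^1)$ for all
$T$ and $\widetilde E_\eps(t)\to E(t)$ for all $t$. The limit $\chi$ is a partition because
$\int_\Omega a_i^2\le C\eps$. The energy inequalities of Theorem~\ref{global} follow from \eqref{ei} and
$E_\eps^0(u)\ge m\sum_i\gamma_i\int_\Omega|\nabla\psi(u_i)|$. It remains to prove \eqref{diss}.

Fix $T>0$ and write
\[
\av f=\frac1\eps\int_0^T\!\!\int_\Omega f .
\]
Let $n_{ij}=-n_{ji}\in C_c^\infty(\Omega\times(0,T);\R^d)$ satisfy $|n_{ij}|\le1$ and have disjoint
supports for different unordered pairs. Put
\begin{gather*}
n_i=\sum_jn_{ij},\qquad v_i=p_i-a_in_i,\qquad y_i=n_i\cdot p_i-a_i=n_i\cdot v_i-a_i(1-|n_i|^2),\\
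r^2=\sum_i\gamma_i\big(|v_i|^2+a_i^2(1-|n_i|^2)\big)
=\sum_i\gamma_i\big(|p_i|^2+a_i^2-2a_i\,n_i\cdot p_i\big).
\end{gather*}
This is the relative energy density of \cite{FLS}, taken in each component. We have
\begin{equation}\label{excess}
\limsup_{\eps\to0}\tfrac12\av{r^2}\le\int_0^TE\,dt-m\sum_i\gamma_i\int_0^T\!\!\int_\Omega n_i\cdot\nabla\chi_i .
\end{equation}
The measures $\omega_{ij}$ are mutually singular. By inner regularity and Lusin's theorem, there is a
sequence of choices of the fields for which
\begin{equation}\label{normals}
n_{ij}\to\nu_{ij}\ \text{ in }L^1(\omega_{ij}),\qquad
n_{ij}\to0\ \text{ in }L^1(\omega_{i'j'})\ \text{ for }\{i',j'\}\ne\{i,j\}.
\end{equation}
Along this sequence the right-hand side of \eqref{excess} tends to $\delta_T$.

We first keep the $n_{ij}$ fixed. For the rest of this section, $C$ and the constants in $O(\cdot)$ depend
only on $d$, $N$, and $\gamma$. Constants $C'$ and terms $o(1)$ may also depend on $\Omega$, $T$, the
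energy bound, and all fixed smooth fields. We write
\[
J_1\approx J_2\qquad\text{if}\qquad|J_1-J_2|\le C\av{r^2}+o(1)\quad\text{as }\eps\to0 .
\]
Up to errors of size $r$, at most two phases are present at each point:

\begin{lemma}\label{two}
Let $i,j,l$ denote distinct indices.
\begin{enumerate}
\item Outside $\supp n_{ij}$ we have $b_{ij}\le Cr$.
\item On $\supp n_{ij}$ we have $a_l+|p_l|\le Cr$ and, with $u_*=1-u_i-u_j$,
\[
a_i^2-b_{ij}^2=u_iu_*\le u_*(1-u_*)\le Cr^2,\qquad |a_i-b_{ij}|+a_iu_*\le Cr .
\]
\item Everywhere we have $|v_i|+|y_i|\le Cr$, $u_iu_ju_l\le Cr^2$, and $p_i=\sum_jb_{ij}n_{ij}+O(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds for $v_i$ and $y_i$ follow from the definition of $r$. So does $a_l+|p_l|\le Cr$ wherever
$n_l=0$. At each point at most two of the $n_l$ are nonzero. Outside $\supp n_{ij}$, one of $n_i,n_j$
vanishes, and $b_{ij}\le\min\{a_i,a_j\}$. On $\supp n_{ij}$ all other $n_l$ vanish, and
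$u_*(1-u_*)\le\sum_{l\ne i,j}a_l^2$. Both $a_i-b_{ij}$ and $a_iu_*$ are at most $\sqrt{u_iu_*}$. Finally,
$u_iu_ju_l\le\min\{a_i^2,a_j^2,a_l^2\}$, and $p_i=\sum_ja_in_{ij}+v_i$.
\end{proof}

\subsection{Estimates of Higher Order}

Let $|p|^2=\sum_i\gamma_i|p_i|^2$, $S^2=\eps^2\sum_i\gamma_i|\nabla p_i|^2$, and
$K=1+(\sum_i\gamma_i)^{1/2}$. Then $\big|r-|p|\big|\le K/2$ and $|\mu_i|\le C(1+S)$.

\begin{lemma}[Large Gradients]\label{large}
For small $\eps$ we have $\av{S^2}\le C'$. Moreover,
\[
\av{b_{ij}^2|G_{ij}|^2}=o(1),\qquad \av{r^3+1_{\{r\ge4K\}}S^2}\approx0 .
\]
\end{lemma}

\begin{proof}
Let $\zeta:[0,\infty)\to[0,1]$ be smooth, nondecreasing, and constant near $0$ and near $\infty$. We apply
\eqref{test} with $U_{ij}=\zeta(|p|)Z_{ij}$. This is allowed, since
$b_{ij}U_{ij}=\zeta(|p|)(u_jp_i-u_ip_j)$. We get $Y_i=\zeta(|p|)p_i$, so the term with $\theta$ is
nonnegative.

For tangential fields $Y,\widetilde Y\in H^1(\Omega)$, polarization of \cite[Theorem 3.1.1.1]{Gr} gives
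\[
\Big|\int_\Omega\Div Y\Div\widetilde Y-\operatorname{tr}(\nabla Y\nabla\widetilde Y)\Big|
\le C'\int_{\partial\Omega}|Y||\widetilde Y| .
\]
The matrices $\nabla p_i$ are symmetric, and
\[
\eps^2\sum_i\gamma_i\nabla p_i:\nabla Y_i=\zeta S^2+\eps^2\zeta'|p|\,\big|\nabla|p|\big|^2\ge\zeta S^2 .
\]
The trace theorem gives $\eps^2\int_{\partial\Omega}|p|^2\le C'\eps\int_\Omega(|p|^2+S^2)$. By
Lemma~\ref{root}, $\av{|Z_{ij}|^4}\le C\av{S^2}$, and therefore
\[
\eps^2\av{|q||Z_{ij}|}\le C\eps^2\av{|q|^2}^{1/2}\av{S^2}^{1/4}\av1^{1/4}\le C'\eps^{7/4}\av{S^2}^{1/4}.
\]
The term $\frac12-u_i$ in $\mu_i$ contributes $-\int\zeta|p|^2$ to the left-hand side of \eqref{test}.
Altogether,
\begin{equation}\label{bochner}
\av{\zeta S^2}\le\av{\zeta|p|^2}+C'\eps\big(1+\av{S^2}\big).
\end{equation}
The choice $\zeta=1$ shows $\av{S^2}\le C'$. Consequently
$\av{b_{ij}^2|G_{ij}|^2}\le C'\eps^4+C\theta^2\av{b_{ij}^4}^{1/2}\av{S^2}^{1/2}=o(1)$.

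Next take $\zeta=0$ on $[0,K]$ and $\zeta=1$ on $[2K,\infty)$. Where $|p|\ge K$ we have $|p|\le2r$, so
\eqref{bochner} gives $\av{1_{\{|p|\ge2K\}}S^2}\approx0$. Finally take $\zeta=0$ on $[0,2K]$ and $\zeta=1$
on $[3K,\infty)$. Integration by parts gives
\[
\av{\zeta|p|^3}=-\sum_i\gamma_i\av{u_i\,\eps\Div(\zeta|p|p_i)}\le C\av{1_{\{|p|\ge2K\}}|p|S}\approx0 .
\]
Since $r\ge4K$ implies $|p|\ge3K$ and $r\le2|p|$, the last assertion follows.
\end{proof}

Where $a_i>0$, the definitions give $\mu_i/\gamma_i=-\eps\Div v_i-a'(u_i)y_i-\eps a_i\Div n_i$. The field
$v_i$ is tangential. For $F\in L^2(0,T;H^1)$ with $|F|\le Ca_i^2$ we thus have
\begin{equation}\label{star}
\av{\mu_iF}=\gamma_i\av{v_i\cdot\eps\nabla F-a'(u_i)\,y_iF}+o(1).
\end{equation}

\begin{lemma}[Chemical Potentials]\label{chem}
For all $i\ne j$,
\[
\av{b_{ij}^2\big(\bar\mu_{ij}^2+|\mu_{ij}-\bar\mu_{ij}|+|\mu_{ij}|\,r\big)}\approx0 .
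\]
\end{lemma}

\begin{proof}
We drop the indices $ij$. Since $u_ja_i\le b$, we have $|\eps\nabla b^2|=|u_jp_i+u_ip_j|\le C(b+r)$. Also
$|a'(u_i)|b^2\le b$. Apply \eqref{star} to $\mu_i$ and $\mu_j$ with $F=b^2\bar\mu$. By \eqref{trunc} and
Lemma~\ref{large},
\[
\av{b^2\mu\bar\mu}\le C\av{b|\bar\mu|r+r^2}+o(1).
\]
As $\mu\bar\mu=\bar\mu^2+|\mu-\bar\mu|$, Young's inequality gives the claim for the first two terms. For
the third, use $b^2|\mu|r\le b|\bar\mu|r+4Kb^2|\mu-\bar\mu|$ where $r<4K$. Where $r\ge4K$, use
$|\mu|r\le C(r^2+S^2)$ and Lemma~\ref{large}.
\end{proof}

\subsection{A Linear Bound for the Equipartition Defect}

We have $a_iy_i=\frac12(|p_i|^2-a_i^2)+O(r^2)$. The Cauchy--Schwarz inequality bounds the integral of this
quantity only by $C'\av{r^2}^{1/2}$. The next result is the main estimate of the article.

\begin{prop}\label{equi}
Let $\lambda$ be smooth with $|\lambda|\le1$ and $\supp\lambda\subset\supp n_{ij}$. Then
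\[
\av{\lambda(\gamma_ia_iy_i+\gamma_ja_jy_j)}\approx0 .
\]
\end{prop}

\begin{proof}
Let $(i,j)=(1,2)$. Write $n,b,\mu,\bar\mu$ for $n_{12},b_{12},\mu_{12},\bar\mu_{12}$, and put
$y=\gamma_1y_1+\gamma_2y_2$. All pointwise estimates below are on $\supp n$, where $n_1=n=-n_2$, and they
follow from Lemma~\ref{two}. Define the linear functional
\[
L(h)=\av{\lambda\,(a^2h')(u_1)\,y}.
\]
Since $a^2\varphi'=a$ and $a_2=a_1+O(r)$, we have to show $L(\varphi)\approx0$.

Call a function $g$ on $[0,1]$ \emph{regular} if it is a smooth function of
$\varphi\in[-\frac\pi2,\frac\pi2]$. Then $g$ and $ag'$ are bounded, and $g(u_1)\in W^{1,4}$. Only finitely
many fixed regular functions will be used, so their bounds are included in $C$. We have
\[
\eps\nabla b^2=(1-2u_1)a_1n+O(r),\qquad b^2g'(u_1)p_1=a_1^3g'(u_1)n+O(a_1r).
\]
Hence
\begin{equation}\label{grad}
\eps\nabla\big(b^2g(u_1)\big)=a_1\,(a^2g)'(u_1)\,n+O\big((|g(u_1)|+a_1)r\big).
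\end{equation}

\step1{For regular $g$ we have $\av{\lambda\mu\,b^2g(u_1)}\approx L(ag)$.}
Apply \eqref{star} to $\mu_1$ and $\mu_2$ with $F=\lambda b^2g(u_1)$. Derivatives of $\lambda$ contribute
$o(1)$. We insert \eqref{grad} and
\begin{align*}
a_1\,n\cdot v_1&=a_1y_1+O(r^2),& a'(u_1)b^2&=(a^2a')(u_1)+O(r),\\
a_1\,n\cdot v_2&=-a_1y_2+O(r^2),& a'(u_2)b^2&=-(a^2a')(u_1)+O(r).
\end{align*}
The claim follows by subtraction, because $a(a^2g)'-a^2a'g=a^2(ag)'$.

\step2{If $h$ is regular and $h(0)=h(1)=\int_0^1h=0$, then $L(h)\approx0$.}
Recall that $a=\frac12\cos\varphi$ and $ds=a\,d\varphi$. So $g=h/a$ and $\kappa(s)=a(s)^{-2}\int_0^sh$ are
regular, and $|\kappa|\le Ca$. By \eqref{grad},
\[
n\cdot\eps\nabla\big(b^2\kappa(u_1)\big)=b^2g(u_1)+O(br+r^2).
\]
Step 1 and Lemma~\ref{chem} therefore give
\[
L(h)\approx\av{\lambda\mu\,b^2g(u_1)}\approx\av{\lambda\bar\mu\,b^2g(u_1)}
\approx\av{\lambda\bar\mu\,n\cdot\eps\nabla(b^2\kappa(u_1))}.
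\]
By \eqref{trunc} and Lemma~\ref{large}, moving $\bar\mu$ inside the gradient costs at most
$C\av{a_1b|G_{12}|}=o(1)$. After that, integration by parts bounds the expression by $C'\eps\av{b^2}=o(1)$.

\step3{Translating one side of the interface.}
Fix a smooth $\eta$ with $\eta=0$ on $[0,\frac13]$ and $\eta=1$ on $[\frac23,1]$, and let
$h_1(s)=((s-1)\eta(s))'$. We show $L(h_1)\approx0$.

In \eqref{test} take $U_{l1}=\lambda\eta(u_1)\sqrt{u_l/u_1}\,n$ for $l\ne1$, and $U_{ll'}=0$ for
$l,l'\ne1$. Then $Y_i=\lambda\eta(u_1)(u_i-\delta_{i1})n$. Since $|U_{l1}|\le Cb_{l1}$, the right-hand side
contributes $o(1)$. We have $\sum_ip_i\cdot Y_i/u_i=-\lambda\,\eta(u_1)u_1^{-1}\,n\cdot\eps\nabla u_1$.
After integration by parts, the term with $\theta$ thus contributes at most $C'\theta$. The terms
containing $\Div(\lambda n)$ contribute at most $C'\eps\sum_l\av{b_{l1}^2|\mu_{l1}|}=o(1)$. What remains is
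\begin{equation}\label{translate}
\Big\langle\lambda\eta(u_1)\sum_i\mu_ip_i\cdot n\Big\rangle
+\Big\langle\lambda\eta'(u_1)(n\cdot p_1)\sum_{l\ne1}u_l\mu_{l1}\Big\rangle=o(1).
\end{equation}

By \eqref{stress}, the first term equals $-\av{\lambda\eta'(u_1)\,p_1\cdot\sum_i\mathsf T_in}+o(1)$. For
$l\ge3$ we have $\mathsf T_l=O(r^2)$. For $i=1,2$, the relation
$\frac12(|p_i|^2+a_i^2)=a_in_i\cdot p_i+O(r^2)$ gives
\[
-\mathsf T_in_i=\gamma_i(n_i\cdot p_i)v_i+O(r^2)=\gamma_ia_iv_i+O(r^2).
\]
Hence $-p_1\cdot\sum_i\mathsf T_in=a_1^2y+O(r^2+r^3)$. By Lemma~\ref{large}, the first term in
\eqref{translate} is $\approx L(\eta)$.

In the second term we have $u_1\ge\frac13$, $u_l=b_{l1}^2/u_1$, and $n\cdot p_1=a_1+O(r)$. For $l\ge3$ we
have $b_{l1}\le Cr$, so these summands are $\approx0$ by Lemma~\ref{chem}. By the same lemma and Step 1
with $g=a\eta'/s$, the summand $l=2$ is
\[
\approx-\av{\lambda\mu\,b^2g(u_1)}\approx L\big((s-1)\eta'\big).
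\]
Adding the two terms gives $L(h_1)\approx0$.

\step4{Conclusion.}
Exchanging the two phases in Step 3 gives $\av{\lambda(a^2h_1')(u_2)y}\approx0$. The function $a^2h_1'$ is
smooth and supported in $[\frac13,\frac23]$. Its values at $u_2$ and at $1-u_1=u_2+u_*$ therefore differ by
at most $Cu_*(1-u_*)\le Cr$. Thus $L(h_2)\approx0$ for $h_2(s)=h_1(1-s)$. Since $h_1(0)=0$, $h_1(1)=1$, and
$\int_0^1h_1=0$, Step 2 applies to $\varphi-\frac\pi2h_1+\frac\pi2h_2$. By linearity, $L(\varphi)\approx0$.
\end{proof}

\subsection{Passage to the Limit}

\begin{proof}[Proof of Theorem~\ref{global}]
Let $(k,A)$ be a test pair. Products such as $q\cdot Q$ are summed over $i<j$.

\step1{Transport by $B$ is generated by an admissible flux.}
Let $\psi_i=\psi(u_i)$, $\Psi=\sum_i\psi_i\ge\psi(1/N)$, and $\Phi_i=\psi_i/\Psi$. Define
\[
c_{ij}=\frac{\psi_j\sqrt{1-u_i}}{\Psi^2\sqrt{u_j}},\qquad
Q_{ij}=\frac1mA(c_{ij}p_i-c_{ji}p_j)-\frac{u_i\Phi_j-u_j\Phi_i}{b_{ij}}\,B .
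\]
The scalar coefficients extend to Lipschitz functions of $(\sqrt{u_1},\dots,\sqrt{u_N})$. Thus $Q_{ij}$
lies in $H^1\cap L^4$ and is tangential. Direct computation and \eqref{skew} give
\begin{equation}\label{Y}
Y_i:=\sum_jb_{ij}Q_{ij}=\eps A\nabla\Phi_i-\eps(u_i-\Phi_i)B,\qquad \Div Y_i=-\eps B\cdot\nabla u_i .
\end{equation}
We use \eqref{test} with $U=Q$. The term with $\theta$ vanishes by dominated convergence, since for every
$\delta>0$
\[
\int_\Omega\nabla\ln(u_i+\delta)\cdot Y_i=\eps\int_\Omega\ln(u_i+\delta)\,B\cdot\nabla u_i=0 .
\]
With \eqref{stress} we obtain $\av{q\cdot Q}=\sum_i\gamma_i\av{p_i\cdot\nabla B\,p_i}$.

Put $\lambda_{ij}=n_{ij}\cdot\nabla B\,n_{ij}$ and $\lambda_i=\sum_j\lambda_{ij}=n_i\cdot\nabla B\,n_i$. Then
\[
p_i\cdot\nabla B\,p_i=a_ip_i\cdot\big((\nabla B+\nabla B^T)n_i-\lambda_in_i\big)
+\lambda_ia_iy_i+v_i\cdot\nabla B\,v_i .
\]
Proposition~\ref{equi}, applied to multiples of the $\lambda_{ij}$, yields
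\begin{equation}\label{qQ}
\Big|\av{q\cdot Q}-m\sum_i\gamma_i\int_0^T\!\!\int_\Omega
\big((\nabla B+\nabla B^T)n_i-\lambda_in_i\big)\cdot\nabla\chi_i\Big|
\le C\|\nabla B\|_\infty\av{r^2}+o(1).
\end{equation}

We also need the size of $Q$. We have $c_{ij}\le Cu_j$ and $c_{ij}+c_{ji}=1+O(\sqrt{1-u_i-u_j})$. So part 3
of Lemma~\ref{two} gives $c_{ij}p_i-c_{ji}p_j=b_{ij}n_{ij}+O(r)$, and hence
\begin{equation}\label{Q}
\big|Q_{ij}-\tfrac1mb_{ij}An_{ij}\big|\le C\Lambda r+C'\eps b_{ij}.
\end{equation}

\step2{Removing the normal derivative of $k$.}
Let
\[
\tilde k_i=k_i-\eps(n_i\cdot\nabla k_i)\,\varphi(u_i),\qquad R_{ij}=b_{ij}\nabla(\tilde k_i-\tilde k_j).
\]
We have $b_{ij}\,\eps\nabla\varphi(u_i)=b_{ij}n_i+O(r)$, since $b_{ij}\le a_i$. With part 1 of
Lemma~\ref{two} this gives
\begin{equation}\label{R}
\big|R_{ij}-b_{ij}(\mathrm{Id}-n_{ij}\otimes n_{ij})\nabla k_{ij}\big|\le C\Lambda r+C'\eps b_{ij}.
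\end{equation}

We test \eqref{cont} with $\tilde k_i\in L^2(0,T;H^1)$. The chain rule in time is valid for the smooth
functions $\varphi(\frac12+\rho(s-\frac12))$, $\rho<1$, in place of $\varphi$. Their derivatives are bounded
by $\varphi'$, so Lemma~\ref{root} allows us to let $\rho\to1$. As the primitive of $\varphi$ is bounded,
\[
\Big[\int_\Omega k\cdot u\Big]_0^T=\int_0^T\!\!\int_\Omega u\cdot\partial_tk-\av{q\cdot R}+o(1).
\]
Similarly, \eqref{Y} and integration by parts give
\[
\av{Q\cdot R}=\sum_i\int_0^T\!\!\int_\Omega\tilde k_i\,B\cdot\nabla u_i
=-\int_0^T\!\!\int_\Omega u\cdot(B\cdot\nabla)k+o(1).
\]
We combine these identities with $[\widetilde E_\eps]_0^T=-\av{|q|^2}$:
\begin{multline}\label{square}
\Big[\widetilde E_\eps-\int_\Omega k\cdot u\Big]_0^T+\int_0^T\!\!\int_\Omega u\cdot D_tk+\av{q\cdot Q}\\
=-\av{(q-Q)\cdot(q-R)}+o(1)\le\tfrac14\av{|Q-R|^2}+o(1).
\end{multline}

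\step3{The limit.}
Let $f_{ij}=|An_{ij}-m(\mathrm{Id}-n_{ij}\otimes n_{ij})\nabla k_{ij}|^2\le C\Lambda^2$ and
$J=\sum_{i<j}\av{f_{ij}b_{ij}^2}$. By \eqref{Q} and \eqref{R},
\[
\av{|Q-R|^2}^{1/2}\le\tfrac1mJ^{1/2}+C\Lambda\av{r^2}^{1/2}+o(1).
\]
Lemma~\ref{two} gives $b_{ij}^2=a_ip_i\cdot n_{ij}+O(b_{ij}r+r^2)$. Therefore
\[
J\le mJ_0+C\Lambda J^{1/2}\av{r^2}^{1/2}+C\Lambda^2\av{r^2}+o(1),\qquad
J_0=\sum_{i<j}\int_0^T\!\!\int_\Omega f_{ij}\,n_{ij}\cdot\nabla\chi_i ,
\]
and so $J^{1/2}\le(m|J_0|)^{1/2}+C\Lambda\av{r^2}^{1/2}+o(1)$.

Insert this bound and \eqref{qQ} into \eqref{square}, and let $\eps\to0$ using \eqref{excess}. The resulting
inequality contains no derivatives of the $n_{ij}$, and its constants do not depend on these fields.
Passing to the limit along \eqref{normals} gives \eqref{diss}.
\end{proof}

\begin{rem}\label{BV}\rm
Suppose $\delta_T=0$, and let $k$ vanish at $t=0$ and $t=T$. Let $\|\cdot\|$ be the norm of
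$\bigoplus_{i<j}L^2(\omega_{ij})$. By \eqref{skew},
$\iint\chi\cdot(B\cdot\nabla)k=-\sum_{i<j}\int A\nu_{ij}\cdot\nabla k_{ij}\,d\omega_{ij}$. So \eqref{diss}
becomes
\[
\int_0^T\!\!\int_\Omega\chi\cdot\partial_tk+\sum_{i<j}\sigma_{ij}\int\nu_{ij}\cdot\nabla B\,\nu_{ij}\,d\omega_{ij}
\le E(0)-E(T)+\frac1{4m}\|A\nu+m\nabla_\Gamma k\|^2 .
\]
Scaling $(k,A)$ and applying the Riesz theorem gives fields $X_{ij}=-X_{ji}$, tangent to $I_{ij}$, with
\begin{gather*}
\partial_t\chi_i=\Div\sum_jX_{ij}\,\omega_{ij},\qquad E(T)+\tfrac1m\|X\|^2\le E(0),\\
\sum_{i<j}\int\big(X_{ij}\cdot A\nu_{ij}-m\sigma_{ij}\,\nu_{ij}\cdot\nabla B\,\nu_{ij}\big)\,d\omega_{ij}=0 .
\end{gather*}
This is a distributional form of \eqref{SD}--\eqref{wall} with the sharp energy inequality.
\end{rem}

\section{Construction of Calibrations}\label{calib}

In this section $\bar\chi$ is a smooth solution and (H) holds. Constants may depend on $\bar\chi$.

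\begin{prop}\label{calibration}
There are tangential fields $\xi_1,\dots,\xi_N\in C^3(\overline\Omega\times[0,T_0])$ and a test pair $(k,A)$
with $k_i=-\Div\xi_i$ such that, for all $i\ne j$, the field $\xi=\xi_{ij}:=(\xi_i-\xi_j)/\sigma_{ij}$ has
the following properties.
\begin{enumerate}
\item $\xi=\nu_{ij}$ on $\Gamma_{ij}(t)$, and $|\xi|<1$ elsewhere.
\item With $\rho=1-|\xi|^2$,
\[
|D_t\rho|+\big|D_t\xi+\nabla B^T\xi-(\xi\cdot\nabla B\,\xi)\xi\big|^2
+\big|A\xi-m(\mathrm{Id}-\xi\otimes\xi)\nabla k_{ij}\big|^2\le C\rho .
\]
\end{enumerate}
Moreover, the flow of $B$ maps the partition $\bar\chi(0)$ to $\bar\chi(t)$.
\end{prop}

\subsection{Extension from Three Sheets}

Let $w_1=(1,0)$, $w_2=(0,1)$, and $w_3=(-1,-1)$. In coordinates $z=(z',z'')\in\R^2\times\R^{d-2}$ consider
the sheets $\{(sw_\beta,z''):s\ge0\}$, $\beta=1,2,3$, with spine $\{z'=0\}$.

\begin{lemma}\label{ext}
Let $\alpha_\beta$ be smooth differential forms of the same degree on the three sheets. Suppose that at each
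point of the spine the $\alpha_\beta$ are restrictions of one alternating form on $\R^d$, and that the same
is true of the $d\alpha_\beta$. Then the $\alpha_\beta$ are locally the pull-backs of one smooth form. For
functions of class $C^{11}$ there is an extension of class $C^9$. The same regularity holds jointly with
respect to parameters.
\end{lemma}

\begin{proof}
For functions $f_\beta(s)$, with $z''$ suppressed, the hypothesis says that the $f_\beta(0)$ coincide and
$\sum f_\beta'(0)=0$. Extend each $f_\beta$ to negative $s$. Then
\[
g(s)=s^{-2}\big(f_3(s)-f_1(-s)-f_2(-s)+f_1(0)\big)
\]
has at most two derivatives fewer than the data. The required extension is
$f_1(z_1)+f_2(z_2)-f_1(0)+z_1z_2\,g(-z_1)$.

In general write $\alpha_\beta=\sum_If_{\beta I}\,dz^I+\sum_Jg_{\beta J}\,ds\wedge dz^J$, with multi-indices
referring to $z''$. On the spine $\sum_\beta g_{\beta J}=0$, so the functions $\int_0^sg_{\beta J}$ have a
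common extension $F_J$. Subtracting $d(\sum_JF_Jdz^J)$, we may assume $g_{\beta J}=0$. The two hypotheses
then say that, on the spine, the $f_{\beta I}$ coincide and $\sum_\beta\partial_sf_{\beta I}=0$. So the
$f_{\beta I}$ extend as well.
\end{proof}

At a point of a junction $\Sigma$, the vectors $\nu_\beta$ span the plane $\Pi$ normal to $\Sigma$. Indeed,
the $\sigma_\beta$ satisfy the strict triangle inequality, so Young's law is the only linear relation among
them. One quarter turn $\mathsf J$ of $\Pi$ maps each $\nu_\beta$ to $\tau_\beta$. Hence
$\sum\sigma_\beta\tau_\beta=0$.

Parametrize the interfaces by maps $F_\beta(s,z'')$ that agree at $s=0$ and satisfy
$\partial_sF_\beta=\sigma_\beta\tau_\beta$ there. By Lemma~\ref{ext} they extend to a local diffeomorphism.
Thus a junction has local coordinates, depending smoothly on $t$, in which the interfaces are the three
model sheets.

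\subsection{The Proof of Proposition~\ref{calibration}}

\step1{The field $A$.}
We construct a smooth skew-symmetric $A$ with $An_\Omega=0$ on $\partial\Omega$ and
\begin{equation}\label{AX}
A\nu_{ij}=X_{ij}\qquad\text{on }\Gamma_{ij}(t).
\end{equation}
These conditions are preserved by partitions of unity, so it suffices to work locally in space and time.
Away from the interfaces take $A=0$.

Near a two-phase point, extend $X_{ij}$ to a tangential field $X$ and $\nu_{ij}$ to a tangential unit field
$e$. At $\partial\Omega$ this is possible by \eqref{wall}: in coordinates with $\Gamma_{ij}=\{z_1=0\}$ and
$\partial\Omega=\{z_2=0\}$, extend the components independently of $z_1$ and normalize $e$. Then take
$A=X\otimes e-e\otimes X$.

At a junction, \eqref{junction} gives $X_\beta=\phi\,\tau_\beta+X_\beta''$ with $\phi$ independent of $\beta$
and $X_\beta''=m\sigma_\beta\nabla_\Sigma H_\beta$. We have $\sum\sigma_\beta X_\beta''=0$. This is trivial for
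$d=2$, and for equal weights it follows from $\sum H_\beta=0$. So there is a linear map
$\mathsf L:\Pi\to T\Sigma$ with $\mathsf L\nu_\beta=X_\beta''$. Extend $\mathsf J$ and $\mathsf L$ by zero on
$T\Sigma$. The skew-symmetric matrix $\phi\mathsf J+\mathsf L-\mathsf L^T$ then satisfies \eqref{AX} at the
given point.

Now identify skew-symmetric matrices with $(d-2)$-forms by
$X\otimes Y-Y\otimes X\mapsto\iota_X\iota_Y\mathrm{vol}$. Then \eqref{AX} says that the pull-back of $A$ to
$\Gamma_\beta$ is $\alpha_\beta=\iota_{X_\beta}\iota_{\nu_\beta}\mathrm{vol}$. We have just verified the first
hypothesis of Lemma~\ref{ext}. By \eqref{SD}, $d\alpha_\beta=-V_\beta\,\iota_{\nu_\beta}\mathrm{vol}$. On
$\Sigma$ this is the restriction of $-\iota_W\mathrm{vol}$, where $W$ is the velocity of $\Sigma$. This is the
second hypothesis, and the lemma provides $A$.

By \eqref{skew}, \eqref{AX}, and \eqref{SD}, we have $B\cdot\nu_{ij}=V_{ij}$. So $D_t$ is tangent to the
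space-time track of each interface and to $\partial\Omega\times[0,T_0]$, and hence to their transversal
intersections. Thus the flow of $B$ transports the partition.

\step2{Local fields $\xi_i$.}
Cover $\overline\Omega$ by finitely many small coordinate neighborhoods adapted to $\bar\chi(0)$. Transport
them, their coordinates $z$, and a subordinate partition of unity by the flow of $B$. This gives tubes
$\mathcal U$ and functions $\eta_{\mathcal U}$ with $D_tz=0$ and $D_t\eta_{\mathcal U}=0$.

In each tube we construct tangential fields $\xi_i^{\mathcal U}\in C^9$ such that
$\xi_{ij}^{\mathcal U}=(\xi_i^{\mathcal U}-\xi_j^{\mathcal U})/\sigma_{ij}$ has property 1. In addition,
$\rho^{\mathcal U}=1-|\xi_{ij}^{\mathcal U}|^2$ will satisfy, on $\supp\eta_{\mathcal U}$,
\begin{equation}\label{flat}
|D_t\rho^{\mathcal U}|\le C\rho^{\mathcal U},\qquad
f^2\le C_f\,\rho^{\mathcal U}\quad\text{for every }f\in C^6(\mathcal U)\text{ vanishing on }\Gamma_{ij}.
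\end{equation}
If $\Gamma_{ij}$ does not meet $\mathcal U$, then \eqref{flat} follows from property 1 by compactness.

If $\mathcal U$ contains one phase, let all fields vanish. If it contains only phases $1$ and $2$, with
$\Gamma_{12}=\{z_1=0\}$, choose $e$ as in Step 1 and put
\[
\xi_1^{\mathcal U}=m\gamma_1\sqrt{1-z_1^2}\;e,\qquad \xi_2^{\mathcal U}=-m\gamma_2\sqrt{1-z_1^2}\;e,\qquad
\xi_l^{\mathcal U}=0\quad(l\ge3).
\]
Then $\rho^{\mathcal U}=z_1^2$ for the pair $12$, and all requirements hold.

Suppose now that $\mathcal U$ contains a junction of phases $1,2,3$, with the pairs $\beta=12,23,31$
corresponding to the model sheets. As in \cite{FHLS,HL}, we rotate the triangle formed by the vectors
$\sigma_\beta\nu_\beta$. Here we also prescribe its side lengths. Let $\ell_\beta\ne0$ be a linear form
vanishing on $w_\beta$, and set
\[
\rho_\beta=\ell_\beta(z')^2+(w_\beta\cdot z')_-^{12},\qquad \vec\rho=(\rho_{12},\rho_{23},\rho_{31}).
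\]
The function $\rho_\beta$ is $C^{11}$, vanishes exactly on $\Gamma_\beta$, and satisfies $D_t\rho_\beta=0$. If
$f\in C^6$ vanishes on $\Gamma_\beta$, Taylor's formula gives $|f|\le C(|\ell_\beta|+(w_\beta\cdot z')_-^6)$.
So $\rho_\beta$ satisfies \eqref{flat}, and we shall arrange $|\xi_\beta^{\mathcal U}|^2=1-\rho_\beta$.

The plane field spanned by $\nabla z_1$ and $\nabla z_2$ contains $\nu_\beta$ along $\Gamma_\beta$. Identify it
with $\mathbb C$ by a smooth orthonormal frame $(e_1,e_2)$. Choose points
$\zeta_1,\zeta_2,\zeta_3\in\mathbb C$, depending smoothly on small $\vec\rho$, with
\[
|\zeta_i-\zeta_j|=\sigma_{ij}\sqrt{1-\rho_{ij}} ,
\]
oriented so that at $\vec\rho=0$ the differences $\zeta_i-\zeta_j$ are a rotation of the vectors
$\sigma_{ij}\nu_{ij}$ on $\Sigma$.

At $\vec\rho=0$ the discs with centers $\zeta_i$ and radii $m\gamma_i$ touch each other. We place the origin
at the center of the circle inscribed in the gap between them. If its radius is $m\gamma_*$, then by Descartes'
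circle theorem $1/\gamma_*$ is the right-hand side of the inequality in (H). That inequality also holds for
equal weights. Hence, at $\vec\rho=0$,
\[
|\zeta_i|=m(\gamma_i+\gamma_*)<\sigma_{il}\qquad\text{for }i\le3<l .
\]
The inequality $|\zeta_i|<\sigma_{il}$ persists in $\mathcal U$ if the neighborhood was chosen small enough.

On $\Gamma_\beta$, $\beta=ij$, define an angle $\vartheta_\beta\in C^{11}$ by
$\sigma_{ij}\nu_{ij}=e^{\mathrm i\vartheta_\beta}(\zeta_i-\zeta_j)$. By Young's law the branches can be chosen
to agree on $\Sigma$. There $\nabla\vec\rho=0$ and $\tau_\beta=\pm\mathrm i\nu_\beta$ with a common sign, so
\[
\partial_{\tau_\beta}\vartheta_\beta
=\pm\,\tau_\beta\cdot\partial_{\tau_\beta}\nu_\beta-e_2\cdot\partial_{\tau_\beta}e_1
=\mp\,(H_\beta+\Div_\Sigma\nu_\beta)-e_2\cdot\partial_{\tau_\beta}e_1 .
\]
Multiply by $\sigma_\beta$ and sum. By \eqref{junction} and $\sum\sigma_\beta\tau_\beta=0$, each of the three
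terms on the right sums to zero. Hence the differentials $d\vartheta_\beta$ are restrictions of one linear form,
and Lemma~\ref{ext} gives a common extension $\vartheta\in C^9$. The fields
\[
\xi_i^{\mathcal U}=e^{\mathrm i\vartheta}\zeta_i(\vec\rho\,)\quad(i\le3),\qquad \xi_l^{\mathcal U}=0\quad(l>3)
\]
have all the required properties.

\step3{Gluing.}
Let $\xi_i=\sum\eta_{\mathcal U}\xi_i^{\mathcal U}\in C^9$. For $\xi=\xi_{ij}$ we have
\[
\rho=1-|\xi|^2=\sum\eta_{\mathcal U}\big(\rho^{\mathcal U}+|\xi_{ij}^{\mathcal U}-\xi|^2\big),
\]
and property 1 follows. The difference $\xi_{ij}^{\mathcal U}-\xi$ vanishes on $\Gamma_{ij}$, and so does its
derivative $D_t$. Thus \eqref{flat} gives $|D_t\rho|\le C\rho$. It also gives $f^2\le C_f\rho$ for every
$f\in C^6$ vanishing on $\Gamma_{ij}$.

It remains to see that the two vector fields in property 2 vanish on $\Gamma_{ij}$. For the first, this is the
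equation for the unit normal of a hypersurface transported by $B$. For the second, note that $\nabla\rho=0$ on
$\Gamma_{ij}$, since $\rho\ge0$ vanishes there. Hence $\Div\xi=\Div_\Gamma\nu_{ij}$ and
$k_{ij}=\sigma_{ij}H_{ij}$ on $\Gamma_{ij}$. Now \eqref{AX} finishes the proof. \qed

\section{The Proof of the Sharp Interface Limit Theorem~\ref{main}}\label{final}

\begin{proof}[Proof of Theorem~\ref{unique}]
Take the fields of Proposition~\ref{calibration}. Since the $\xi_i$ are tangential,
\[
\mathcal E(t):=E(t)-\int_\Omega k\cdot\chi
=E(t)-P(\chi(t))+\sum_{i<j}\sigma_{ij}\int_{I_{ij}(t)}(1-\xi\cdot\nu)\,d\mathcal H^{d-1}.
\]
Here and below $\xi=\xi_{ij}$, and $\nu$ is the normal of $I_{ij}(t)$. The function $\mathcal E$ is bounded and
nonnegative, $\mathcal E(0)=0$, and $\delta_T\le\int_0^T\mathcal E$. We shall use
\begin{equation}\label{coercive}
|\nu-\xi|^2+\rho=2(1-\xi\cdot\nu),\qquad (\nu-\xi)\cdot\xi=\rho-(1-\xi\cdot\nu).
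\end{equation}

As $\Div B=0$, we have $D_tk_i=-\Div(D_t\xi_i-\nabla B\,\xi_i)$. The field in parentheses is
$\partial_t\xi_i+[B,\xi_i]$ and is therefore tangential. Thus the second and third terms in \eqref{diss} add up
to $\sum_{i<j}\sigma_{ij}\int\Theta\,d\omega_{ij}$, where
\begin{align*}
\Theta&=\nu\cdot D_t\xi+\nu\cdot\nabla B(\nu-\xi)\\
&=(\nu-\xi)\cdot\nabla B(\nu-\xi)+(\nu-\xi)\cdot(D_t\xi+\nabla B^T\xi)-\tfrac12D_t\rho .
\end{align*}
Property 2 and \eqref{coercive} give $|\Theta|\le C(1-\xi\cdot\nu)$. They also give
\[
|A\nu-m(\mathrm{Id}-\nu\otimes\nu)\nabla k_{ij}|^2\le C(|\nu-\xi|^2+\rho)\le C(1-\xi\cdot\nu).
\]
So \eqref{diss} implies $\mathcal E(T)\le C\int_0^T\mathcal E\,dt$ for all $T\le T_0$. By Gronwall's lemma,
$\mathcal E=0$.

It follows that $E=P(\chi)$ and, by property 1, that $I_{ij}(t)\subset\Gamma_{ij}(t)$ up to null sets. Hence
$\chi(t)$ is constant on each component of $\Omega\setminus\bigcup\Gamma_{ij}(t)$. These components are
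transported by $B$. The constant values lie in a finite set and depend continuously on $t$. They therefore keep
their initial values, that is, $\chi=\bar\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{global} and \eqref{prepared}, every sequence $\eps\to0$ has a subsequence converging to a
dissipative solution with $\chi(0)=\bar\chi(0)$ and $E(0)=P(\bar\chi(0))$. By Theorem~\ref{unique}, this solution
is $(\bar\chi,P(\bar\chi))$ on $[0,T_0]$. Both convergence statements follow.

To construct initial data, let $d_i$ be the signed distance to $\bigcup_j\Gamma_{ij}(0)$, positive in phase $i$.
Let $U(s)=\frac12(1+\sin s)$ for $|s|\le\frac\pi2$, extended by $0$ and $1$. Put
\[
u_i^\eps(0)=U(d_i/\eps)\Big/\sum_lU(d_l/\eps).
\]
The denominator is at least $\frac12$. It equals $1$ outside a $C\eps$-neighborhood of the junctions, which has
volume at most $C\eps^2$ and carries energy at most $C\eps$. Elsewhere the data are the profile $U$ across a single
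interface. Since $U'=a(U)$ and $\int_\R a(U)^2=m$, we get $E_\eps^0(u^\eps(0))\to P(\bar\chi(0))$. Together with
\eqref{temp} this gives \eqref{prepared}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{angle}]
Let $D(t)$ be the enclosed region and $D'(t)$ its mirror image in the line. Choose $\gamma_1=\gamma_2$ and
$m^2(\gamma_1+\gamma_3)=1$, so that \eqref{SD} on $\Gamma_{13}$ and $\Gamma_{23}$ reads $V=-\partial_{ss}\kappa$.

For $\alpha=\frac\pi2$, take a large smooth domain in the upper half-plane whose boundary contains a long segment
of the line. Let $D(t)$ be phase $1$ and its complement phase $3$.

For $\alpha\ne\frac\pi2$, require $\gamma_1/(\gamma_1+\gamma_3)=|\cos\alpha|$, and let $\Omega$ be a large disc
centered on the line. If $\alpha>\frac\pi2$, let $D(t)$ and $D'(t)$ be phases $1$ and $2$, and let the rest be
phase $3$. If $\alpha<\frac\pi2$, let the lens formed by $D(t)$ and $D'(t)$ be phase $3$, and let the rest of the
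upper and lower half-disc be phases $1$ and $2$.

In both cases $\Gamma_{12}$ lies in the line, and $\sigma_{12}=2\sigma_{13}|\cos\alpha|$ is Young's law. At the
junctions we have $H_{12}=0$ and, by symmetry, $H_{23}+H_{31}=0$. All three fluxes vanish there. So in every case
we have a smooth solution, and Theorem~\ref{main} applies.
\end{proof}

\begin{thebibliography}{99}\footnotesize

\bibitem{AB} H.~Abels and J.~Butz. A blow-up criterion for the curve diffusion flow with a contact angle.
arXiv:1810.07257.

\bibitem{ABC} N.~D. Alikakos, P.~W. Bates, and X.~Chen. Convergence of the Cahn--Hilliard equation to the
Hele-Shaw model. {\em Arch. Ration. Mech. Anal.}, 128:165--205, 1994.

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. {\em Functions of bounded variation and free
discontinuity problems}. Oxford University Press, 2000.

\bibitem{BL} F.~Boyer and C.~Lapuerta. Study of a three component Cahn--Hilliard flow model.
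{\em M2AN Math. Model. Numer. Anal.}, 40:653--687, 2006.

\bibitem{CEN} J.~W. Cahn, C.~M. Elliott, and A.~Novick-Cohen. The Cahn--Hilliard equation with a concentration
dependent mobility: motion by minus the Laplacian of the mean curvature. {\em European J. Appl. Math.},
7:287--301, 1996.

\bibitem{CNP} E.~A. Carlen, A.~Novick-Cohen, and L.~Peres Hari. Connecting the deep quench obstacle problem with
surface diffusion via their steady states. arXiv:2312.11098.

\bibitem{Ch} X.~Chen. Global asymptotic limit of solutions of the Cahn--Hilliard equation.
{\em J. Differential Geom.}, 44:262--311, 1996.

\bibitem{EL} T.~Eiter and R.~Lasarzik. Existence of energy-variational solutions to hyperbolic conservation laws.
{\em Calc. Var. Partial Differential Equations}, 63, 2024.

\bibitem{EG} C.~M. Elliott and H.~Garcke. Diffusional phase transitions in multicomponent systems with a
concentration dependent mobility matrix. {\em Physica D}, 109:242--256, 1997.

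\bibitem{FHLS} J.~Fischer, S.~Hensel, T.~Laux, and T.~Simon. The local structure of the energy landscape in
multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions. arXiv:2003.05478.

\bibitem{FLS} J.~Fischer, T.~Laux, and T.~Simon. Convergence rates of the Allen--Cahn equation to mean curvature
flow: a short proof based on relative entropies. {\em SIAM J. Math. Anal.}, 52, 2020.

\bibitem{FM} J.~Fischer and A.~Marveggio. Quantitative convergence of the vectorial Allen--Cahn equation towards
multiphase mean curvature flow. {\em Ann. Inst. H. Poincar\'e C}, 41, 2024.

\bibitem{GG} H.~Garcke and M.~G\"o{\ss}wein. On the surface diffusion flow with triple junctions in higher space
dimensions. {\em Geom. Flows}, 5, 2020.

\bibitem{GKNZ} H.~Garcke, P.~Knopf, R.~N\"urnberg, and Q.~Zhao. A diffuse-interface approach for solid-state
dewetting with anisotropic surface energies. {\em J. Nonlinear Sci.}, 33:34, 2023.

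\bibitem{GN} H.~Garcke and A.~Novick-Cohen. A singular limit for a system of degenerate Cahn--Hilliard equations.
{\em Adv. Differential Equations}, 5:401--434, 2000.

\bibitem{Gr} P.~Grisvard. {\em Elliptic problems in nonsmooth domains}. Pitman, 1985.

\bibitem{HL} S.~Hensel and T.~Laux. Weak-strong uniqueness for the mean curvature flow of double bubbles.
arXiv:2108.01733.

\bibitem{HM} S.~Hensel and M.~Moser. Convergence rates for the Allen--Cahn equation with boundary contact energy:
the non-perturbative regime. arXiv:2112.11173.

\bibitem{KL} M.~Kroemer and T.~Laux. A uniqueness and stability principle for surface diffusion.
arXiv:2212.12487.

\bibitem{LMS} A.~A. Lee, A.~M\"unch, and E.~S\"uli. Sharp interface limits of the Cahn--Hilliard equation with
degenerate mobility. arXiv:1507.02410.

\bibitem{LV} P.-L. Lions and C.~Villani. R\'egularit\'e optimale de racines carr\'ees.
{\em C. R. Acad. Sci. Paris S\'er. I Math.}, 321:1537--1541, 1995.

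\bibitem{LM} S.~Luckhaus and L.~Modica. The Gibbs--Thompson relation within the gradient theory of phase
transitions. {\em Arch. Ration. Mech. Anal.}, 107:71--83, 1989.

\bibitem{Mu} W.~W. Mullins. Theory of thermal grooving. {\em J. Appl. Phys.}, 28:333--339, 1957.

\end{thebibliography}
\end{document}
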